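\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\M}{\mathbf{M}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Zh}{\widehat{\mathbf{Z}}^{\times}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\begin{center}
\textbf{Irrational Generalised Moonshine for All Commuting Pairs}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove Norton's refinement of the Generalised Moonshine conjectures. The modular functions attached to commuting pairs in the Monster can be normalised so that their transformation constants are 24th roots of unity and so that, after a rational translation of $\tau$, all their coefficients lie in $\Q(\sqrt{-1},\sqrt2,\sqrt3,\sqrt5,\sqrt7,\sqrt{11})$. After a further rescaling of $\tau$, each nonconstant function is a hauptmodul for a group containing some $\Gamma_0(N)$. We list the possible fixing groups for pairs generating $\Z_p\times\Z_p$ with $p\geq5$.

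PACS: 11.25.Hf, 02.10.De, 02.20.Bb

Key Words: Moonshine, Orbifolds, Modular Units, Galois Symmetry.
\end{abstract}

\section{Introduction}

The Moonshine Module $V$ of Frenkel, Lepowsky and Meurman \cite{FLM} is a holomorphic vertex operator algebra (VOA) of central charge 24 on which the Monster $\M$ acts as the full automorphism group. The graded trace of $g\in\M$ is the Thompson series $T_g$. Borcherds \cite{B} proved the conjecture of Conway and Norton \cite{CN} that $T_g$ is the hauptmodul for a specified genus zero group. Tuite \cite{T} related this property to the prediction that a cyclic orbifold of $V$ is either $V$ or the Leech lattice VOA $V_\Lambda$. That prediction has since been proved \cite{PPV,C2}.

Norton \cite{N1} attached to each commuting pair $g,h\in\M$ a Generalised Moonshine Function (GMF), and conjectured that it is constant or a hauptmodul. Ivanov and Tuite \cite{IT1,IT2} studied GMFs by orbifold methods, assuming the uniqueness of $V$. In \cite{IT2} they treated irrational GMFs with $g$ Fricke and $g,h$ of the same prime order $p$. For $p=5,7,11$ they found quadratic irrationalities and fixing groups containing $\Gamma_0(p^2)$. Following work of H\"ohn \cite{H}, Carnahan \cite{C1} proved the hauptmodul property for all pairs. His theorem does not say which irrationalities occur, and it leaves open Norton's refined conjecture \cite{N2}, which we take in the form recorded in \cite[\S1.1]{C1}. This asserts that the transformation constants are 24th roots of unity, and that after a rational translation of $\tau$ the coefficients generate fields with Galois group of exponent 2. Towards the first assertion, Carnahan \cite[Theorem 6.2]{C2} showed that the constants are roots of unity for nonconstant GMFs. Johnson-Freyd \cite{JF1,JF2} obtained the corresponding order 24 for the Monster's orbifold anomaly, under regularity assumptions. We know of no earlier proof of the second assertion.

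In the present paper we prove both assertions for all commuting pairs. We also place all the coefficients in one field of degree 64, and we extend the $\Gamma_0(p^2)$ invariance of \cite{IT2} to every pair. The proof compares two rational structures, that of $V$ and that of the Leech lattice $\Lambda$. Together with the hauptmodul property they force a symmetry at every cusp. The appearance of 24 through squares of Galois automorphisms is the mechanism of \cite{CoG,JF2}. That hauptmoduls for groups containing $\Gamma_0(N)$, with width one at $\infty$, have multiquadratic coefficients is due to Cummins and Gannon \cite{CG}. Our conclusion at the cusps resembles one of the conditions by which Conway, McKay and Sebbar \cite{CMS} characterised the groups of Monstrous Moonshine.

Section 2 collects what we need about the Moonshine Module, its abelian orbifolds and GMFs. In Section 3 we state the main theorem, normalise the GMFs using Galois conjugation of twisted sectors, and analyse their expansions at the cusps. We then treat $\langle g,h\rangle\simeq\Z_p\times\Z_p$. For $p=5,7,11$ the list obtained contains the groups of \cite{IT2}, with no uniqueness assumption. For $p=13$ it corrects \cite{IT2}: the group proposed there has genus three, and the GMFs are in fact rational up to translation.

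\section{Generalised Moonshine}

\subsection{The Moonshine Module and Monstrous Moonshine}

Put $e(x)=\exp(2\pi ix)$ and $q=e(\tau)$. Let $\mu$ be the group of all roots of unity. For a torsion abelian group $X$ and $x\in X$, we write $X_p$ and $x_p$ for the $p$-primary components. In particular $\mu_p$ denotes \emph{all} roots of unity of $p$-power order.

Each $g\in\M$ has a unique irreducible twisted module $V(g)$, with graded dimension $T_g(-1/\tau)$ \cite{DLM,EMS}. A \emph{lift} of an element $h$ of the centraliser $C_g$ is an invertible operator $\hat h$ on $V(g)$ with $\hat hY(v,z)\hat h^{-1}=Y(hv,z)$. Lifts exist and are unique up to scalars. Our convention is that $e(L_0)$ is a lift of $g$. We use the following known facts.

\smallskip
(M1) If $g$ is Fricke and $T_g$ has level $N$, then the lowest weight of $V(g)$ is $1-1/N$, the lowest weight space is a line, and $V(g)_1=0$. If $g$ is non-Fricke, all weights of $V(g)$ are at least 1. The type of $g$ depends only on $\langle g\rangle$. The classes $1A$, $3A$, $3C$ are Fricke, and every non-Fricke element of 2-power order has a power in $2B$ \cite{CN,B}.

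(M2) If $g$ is non-Fricke and $V(g)$ has vectors of integral weight, then the cyclic orbifold of $V$ by $g$ is isomorphic to $V_\Lambda$ \cite[\S4]{C2}. This orbifold is an extension of $V^{\langle g\rangle}$ containing the integral weight part of $V(g)$.

(M3) $V$ has a $\Q$-form stable under $\M$ \cite{FLM,C3}.

(M4) The centraliser $3^{1+12}.2.\mathrm{Suz}$ of a $3B$ element is perfect. An element of order $9p$, with $p\geq5$ prime, has order 45 and centraliser of order 135. The largest prime whose square divides $|\M|$ is 13. There is no element of order 169, and no element of order $13\ell$, with $\ell\neq13$ prime, has centraliser of order divisible by 169 \cite{ATLAS}.

\subsection{Abelian Orbifolds}

Let $U$ be $V$ or $V_\Lambda$ and let $G$ be a finite solvable group of automorphisms of $U$. Then $U^G$ is rational and $C_2$-cofinite \cite{Mi,CM}. By \cite{DRX}, its irreducible modules are the multiplicity spaces of the irreducible projective representations of $C_G(y)$ in the twisted modules $U(y)$, with $y$ running over the conjugacy classes of $G$. For $G$ abelian, the quantum dimension of such a module is the degree of the projective representation. Modules of quantum dimension one are exactly the simple currents \cite{DJX}.

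From now on $A=\langle g,h\rangle$ for a commuting pair $g,h\in\M$, and $J=\mathrm{Hom}(A,\C^\times)$, written additively. Thus $V=\bigoplus_{j\in J}W_j$ is the decomposition into eigenspaces of $A$. The next lemma is familiar from the theory of twisted quantum doubles; for cyclic $A$ see \cite{EMS}.

\begin{lem}\label{pointed}
Every irreducible $V^A$-module is a simple current.
\end{lem}

\begin{proof}
Let $D$ be the group of simple currents $W_\delta$. The conformal weight modulo 1 is a quadratic form $\Delta$ on $D$, with bilinear form $(\delta,\eta)=\Delta(\delta+\eta)-\Delta(\delta)-\Delta(\eta)$. If $W_\delta\subset V(u)$, the action of $W_j\subset V$ carries $W_\delta$ to $W_{\delta+j}$ and multiplies the eigenvalue of a lift of $v\in A$ by $j(v)$. Applying this to $e(L_0)$ gives
\begin{equation}\label{sector}
e((\delta,j))=j(u).
\end{equation}
Hence $\delta\mapsto u$ is a homomorphism $D\to A$. The lifts of $A$ on $V(g)$ commute, since $e(L_0)$ is central and $A/\langle g\rangle$ is cyclic. The same holds on $V(h)$. So the image of $D$ contains $g$ and $h$, and every $V(u)$ contains a simple current. The cocycle of $A$ on $V(u)$ therefore has a projective representation of degree one, and so all its irreducible representations have degree one.
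\end{proof}

We say that $\delta$ \emph{lies over} $u$ if $W_\delta\subset V(u)$. We have $D/J=A$ and $J^\perp=J$. By (M1), all $W_\delta$ with $\delta\neq0$ have positive weight. So by \cite[Theorem 3.4]{EMS} the characters $\chi_\delta=\Tr_{W_\delta}q^{L_0-1}$ satisfy
\begin{equation}\label{weil}
\chi_\delta(\tau+1)=e(\Delta(\delta))\chi_\delta(\tau),\qquad
\chi_\delta(-1/\tau)=\frac1{|A|}\sum_{\eta\in D}e(-(\delta,\eta))\chi_\eta(\tau).
\end{equation}
Fix an integer $L\geq2$ that annihilates both $D$ and $\Delta$.

\subsection{Properties of Generalised Moonshine Functions}

A GMF for $(g,h)$ is a function $\Tr_{V(g)}(\hat hq^{L_0-1})$ with $\hat h$ a lift of finite order. It is determined by the pair up to a root of unity, and conjugate pairs have the same GMFs. Choose $\alpha,\beta\in D$ over $g,h$. By (\ref{sector}), the operator acting on each $W_\delta\subset V(g)$ as $e((\delta,\beta))$ is a lift of $h$. So the GMFs for $(g,h)$ are the multiples by roots of unity of
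\begin{equation}\label{Z}
Z_{\alpha,\beta}=\sum_{\delta\in\alpha+J}e((\delta,\beta))\chi_\delta .
\end{equation}
For $j\in J$ we have $Z_{\alpha+j,\beta}=Z_{\alpha,\beta}$ and $Z_{\alpha,\beta+j}=e((\alpha,j))Z_{\alpha,\beta}$. Write $f|\gamma$ for $\tau\mapsto f(\gamma\tau)$. We need three further properties.

\smallskip
(i) For $\gamma=\mat abcd\in SL(2,\Z)$,
\begin{equation}\label{SL}
Z_{\alpha,\beta}|\gamma=e\bigl(-ab\,\Delta(\alpha)-bc\,(\alpha,\beta)-cd\,\Delta(\beta)\bigr)\,Z_{a\alpha+c\beta,\,b\alpha+d\beta}.
\end{equation}
For the two standard generators this follows from (\ref{weil}). The exponent is the integral expression for $\frac12[(\alpha,\beta)-(a\alpha+c\beta,b\alpha+d\beta)]$, so it is a cocycle, and the general case follows. In particular $Z_{\alpha,\beta}$ is fixed by $\Gamma(L)$.

(ii) Let $\mathcal F$ be the field of modular functions for congruence subgroups with coefficients in a cyclotomic field. For $t\in\Zh=\prod_p\Z_p^\times$, where in this formula and below $\Z_p^\times$ means the $p$-adic units, let $\sigma_t$ act on $q$-coefficients by $\zeta\mapsto\zeta^t$ for $\zeta\in\mu$. Let $d_t=\mathrm{diag}(t,t^{-1})$ act on a function of level $N$ through any matrix of $SL(2,\Z)$ congruent to it modulo $N$. Put
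\[
S_tf=\sigma_{t^2}(f|d_t).
\]
In Shimura's action of the adelic group $GL(2)$ on $\mathcal F$ \cite[Ch.~6]{Shim}, $S_t$ is the scalar matrix $t$. Hence the $S_t$ form a continuous action of $\Zh$, and they commute with $f\mapsto f|\gamma$ for all $\gamma\in GL^+(2,\Q)$. From (\ref{Z}) and (\ref{SL}),
\begin{equation}\label{three}
\sigma_tZ_{\alpha,\beta}=Z_{\alpha,t\beta},\qquad
Z_{\alpha,\beta}|d_t=Z_{t\alpha,t^{-1}\beta},\qquad
S_tZ_{\alpha,\beta}=Z_{t\alpha,t\beta}.
\end{equation}
The fixed field $K$ of all the $\sigma_{t^2}$ is the compositum of all quadratic fields. Its roots of unity are the 24th roots.

(iii) By Carnahan's theorem \cite{C1}, a nonconstant GMF $f$ is a hauptmodul. That is, if $\Gamma_f\subset PSL(2,\mathbf R)$ is its fixing group, then $f$ maps the compactified quotient of the upper half plane by $\Gamma_f$ isomorphically onto the Riemann sphere. By (M1) and (\ref{SL}), $f|\gamma$ has a pole at $\infty$ exactly when $g^ah^c$ is Fricke, and its leading coefficient is then a root of unity.

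\section{Irrational GMFs for All Commuting Pairs}

Call a GMF $f$ \emph{normalised} if $S_tf=f$ for all $t\in\Zh$. Let
\[
K_0=\Q(\sqrt{-1},\sqrt2,\sqrt3,\sqrt5,\sqrt7,\sqrt{11}).
\]

\begin{thm}\label{main}
Every commuting pair $g,h\in\M$ has a normalised GMF. Choose one, $Z(g,h;\tau)$, for each pair. Then the following hold.
\begin{itemize}
\item[(a)] For $x\in\M$ and $\gamma=\mat abcd\in SL(2,\Z)$ there are 24th roots of unity $\zeta,\zeta'$ with
\[
Z(xgx^{-1},xhx^{-1};\tau)=\zeta Z(g,h;\tau),\qquad
Z(g^ah^c,g^bh^d;\tau)=\zeta'Z(g,h;\gamma\tau).
\]
\item[(b)] There is $\kappa\in\Q$ such that all coefficients of $Z(g,h;\tau+\kappa)$ lie in $K_0$.
\item[(c)] If $Z(g,h;\tau)$ is nonconstant, there is a rational $w>0$ such that the fixing group of $Z(g,h;w\tau+\kappa)$ contains some $\Gamma_0(N)$ and its translations are exactly the integer translations.
\end{itemize}
\end{thm}

\subsection{Galois Conjugation and Normalised GMFs}

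Let $\sigma\in\Aut\C$. By (M3) there is a $\sigma$-semilinear automorphism $\theta$ of $V$ commuting with $\M$. For a $V^A$-module $W$, let $W^\sigma=\C\otimes_\sigma W$, where $\theta v$ acts by $1\otimes Y(v,z)$. Twisted modules and intertwining operators are conjugated in the same way.

\begin{lem}\label{galois}
Suppose that $\sigma$ acts on $\mu$ as $\sigma_{1/t}$, and define $\pi$ by $W_\delta^\sigma\simeq W_{\pi\delta}$. Then $\pi$ is an isometry of $D$ with $\chi_{\pi\delta}=\chi_\delta$. It acts as $t^{-1}$ on $J$ and as $t$ on $D/J$. Moreover
\begin{equation}\label{ct}
S_tZ_{\alpha,\beta}=c_tZ_{\alpha,\beta},\qquad c_t=e\bigl(-t(\alpha,\pi\beta-t\beta)\bigr).
\end{equation}
\end{lem}

\begin{proof}
Conjugation preserves fusion rules. It also preserves graded dimensions, because the weights are rational. The map $\theta$ sends $W_j$ to $W_{j/t}$, and the action on $D/J$ follows by duality. Thus $Z_{\pi\alpha,\pi\beta}=Z_{\alpha,\beta}$. Since $\pi\alpha-t\alpha$ and $\pi\beta-t\beta$ lie in $J$, the left side is $c_t^{-1}Z_{t\alpha,t\beta}$.
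\end{proof}

We must show that the factors $c_t$ can be removed by rescaling. The difficulty lies in their 2- and 3-components. For the first we pass to the Leech lattice. Let $O(\hat\Lambda)=2^{24}.\mathrm{Co}_0$ be the usual group of lifts of isometries of $\Lambda$ to $V_\Lambda$. It preserves the standard $\Q$-form of $V_\Lambda$, and we use this form to conjugate modules.

\begin{lem}\label{lattice}
Let $G\subset O(\hat\Lambda)$ be a 2-group and let $\sigma$ fix $\mu_2$ pointwise. Then $W^\sigma\simeq W$ for every irreducible $V_\Lambda^G$-module $W$.
\end{lem}

\begin{proof}
Let $E=\Q(\mu_2)$ and $y\in G$. Let $\nu$ be the isometry underlying $y$, and write $\lambda_0$ for the orthogonal projection of $\lambda\in\Lambda$ to the fixed space of $\nu$. We recall the construction of $V_\Lambda(y)$ \cite{Le,DL}. It is the tensor product of a twisted Heisenberg Fock space with a vacuum space $\Omega$, and
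\[
Y(e^\lambda,z)=n_\lambda E^-(\lambda,z)E^+(\lambda,z)X_\lambda z^{\lambda_0(0)+r_\lambda}.
\]
Here $E^\pm$ are the usual exponentials of Heisenberg modes. The constants $n_\lambda\in E^\times$ and $r_\lambda\in\Q$ depend only on the inner products $\langle\nu^i\lambda,\lambda\rangle$. The operators $X_\lambda$ act on $\Omega$ and satisfy $X_\lambda X_{\lambda'}\in\mu_2X_{\lambda+\lambda'}$. The space $\Omega$ is a sum of finite-dimensional eigenspaces $\Omega_x$ for the zero modes, with $x$ running over one coset of the projected lattice in $\Lambda\otimes\Q$, and $X_\lambda\Omega_x=\Omega_{x+\lambda_0}$. The $X_\lambda$ with $\lambda_0=0$ have 2-power order and act irreducibly on each $\Omega_x$.

The references treat the standard lift of $\nu$. Any other lift in $O(\hat\Lambda)$ is conjugate, by an inner automorphism of 2-power order, to the product of the standard lift and $e(k(0))$, with $k\in\Lambda\otimes\Z[\frac12]$ fixed by $\nu$. The conjugation multiplies each $X_\lambda$ by an element of $\mu_2$, and the extra factor shifts the eigenvalues $x$ by $\pm k$ \cite{Li}. So the description applies to every $y$.

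Choose a finite 2-group $\hat G$ of lifts of $C_G(y)$ to $V_\Lambda(y)$. It preserves $\Omega$, and a lift of $c$ conjugates $X_\lambda$ to $\pm X_{c\lambda}$. So $\hat G$ normalises the group $\mathcal X=\bigcup_\lambda\mu_2X_\lambda$, and $\mathcal G=\mathcal X\hat G$ permutes the $\Omega_x$ transitively. Let $\mathcal G_x$ be the stabiliser of $\Omega_x$. The $|\hat G|$-th power of an element of $\mathcal G_x$ lies in $\mu_2X_\lambda$ for some $\lambda$ with $\lambda_0=0$. Hence every element of $\mathcal G_x$ has 2-power order, and $\sigma$ fixes the character of the irreducible $\mathcal G_x$-module $\Omega_x$. There is therefore a $\sigma$-semilinear bijection of $\Omega_x$ commuting with $\mathcal G_x$.

Since $\Omega$ is induced from $\Omega_x$, this bijection extends to one of $\Omega$ that commutes with $\mathcal G$ and preserves each eigenspace. Extend it to a bijection $\Phi$ of $V_\Lambda(y)$ commuting with the Heisenberg modes of $\Lambda\otimes E$. Then $\Phi$ commutes with $\hat G$. It also commutes with the vertex operators of the generators of the standard $E$-form of $V_\Lambda$, hence with those of the whole $E$-form. As $\sigma$ fixes the characters of $\hat G$, the map $\Phi$ preserves each $\hat G$-isotypic component. These components are multiples of irreducible $V_\Lambda^G$-modules, and every irreducible module occurs for some $y$.
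\end{proof}

\begin{lem}\label{eps}
Let $\ell=2$ or $3$ and let $\sigma$ fix $\mu_\ell$ pointwise. If $\ell=3$, suppose that some prime $p\geq5$ divides $|A|$. Then $\pi$ is the identity on $D_\ell$.
\end{lem}

\begin{proof}
By Lemma \ref{galois}, $\pi$ is trivial on $J_\ell$ and on $D_\ell/J_\ell=A_\ell$. So for $\delta\in D_\ell$ over $u$ we have $\pi\delta=\delta+j_u$, where $u\mapsto j_u\in J_\ell$ is a homomorphism. Put $\varepsilon(u,v)=j_u(v)$. This bicharacter of $A_\ell$ is alternating, because $\Delta(\pi\delta)=\Delta(\delta)$. We must show that it is trivial.

Since $\sigma$ fixes the eigenvalues of $u$, we have $V(u)^\sigma\simeq V(u)$. So there is a $\sigma$-semilinear bijection $\Phi$ of $V(u)$ with $\Phi Y(v,z)\Phi^{-1}=Y(\theta v,z)$. It maps $W_\delta$ to $W_{\pi\delta}$. For a lift $\hat v$ of $v\in A_\ell$ of $\ell$-power order, comparison of eigenvalues gives
\begin{equation}\label{intrinsic}
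\Phi\hat v\Phi^{-1}=\varepsilon(u,v)^{-1}\hat v .
\end{equation}
Thus $\varepsilon(u,v)$ depends only on $u$, $v$ and $\sigma$, and not on $A$. If $u$ is Fricke, both $\Phi$ and $\hat v$ preserve the lowest weight line, so $\varepsilon(u,v)=1$.

Let $\ell=3$. By (M4), $A$ has no subgroup $\Z_9\times\Z_9$, so $A_3=\langle u,v\rangle$ with $u^3=1$. It suffices to show that $\varepsilon(u,v)=1$, and we may assume $u\in3B$. Then $C_u$ is perfect. The commutator subgroup $\hat C$ of the group of all lifts is therefore finite and perfect, and it maps onto $C_u$. The map $\hat c\mapsto\Phi\hat c\Phi^{-1}\hat c^{-1}$ is a homomorphism $\hat C\to\C^\times$, so it is trivial. Taking $\hat v\in\hat C$ in (\ref{intrinsic}) gives the claim.

Let $\ell=2$. By (\ref{intrinsic}) we may assume $A=A_2$. If all elements of $A$ are Fricke we are done. Otherwise $A$ contains some $u\in2B$, by (M1). Then $V^{\langle u\rangle}=V_\Lambda^+$ \cite{FLM}, and
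\[
C_u/\langle u\rangle=\Aut V_\Lambda^+=2^{24}.\mathrm{Co}_1
\]
is the quotient of $O(\hat\Lambda)$ by the lift of $-1$ \cite{FLM,Sh}. Both $\theta$ and the standard semilinear automorphism of $V_\Lambda^+$ commute with this group, which has trivial centre. So they agree on $V_\Lambda^+$. Finally $V^A=V_\Lambda^G$, where $G$ is the preimage of $A/\langle u\rangle$ in $O(\hat\Lambda)$. Lemma \ref{lattice} gives $\pi=1$.
\end{proof}

\begin{prop}\label{normal}
Every commuting pair has a normalised GMF, unique up to a 24th root of unity.
\end{prop}

\begin{proof}
We may assume $Z_{\alpha,\beta}\neq0$. For odd $p$ let $t_p$ be a topological generator of $\Z_p^\times$, and let $t_2=5\in\Z_2^\times$. View $t_p$ in $\Zh$, with all other components equal to 1. The $t_p$ and $-1$ generate $\Zh$ topologically, and $S_{-1}$ is the identity. If $p\nmid|A|$, then $t_p$ acts trivially on $D$ and $c_{t_p}=1$.

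Replacing $Z_{\alpha,\beta}$ by $f=\zeta Z_{\alpha,\beta}$ multiplies $c_{t_p}$ by $\zeta_p^{t_p^2-1}$. Since $\mu_p$ is divisible and $t_p^2\neq1$, we can choose $\zeta$ so that $S_{t_p}f=C_pf$ with $(C_p)_p=1$ for every $p$. We claim that also $(C_p)_\ell=1$ for each prime $\ell\neq p$.

If $\ell\geq5$, the relation $S_{t_p}S_{t_\ell}=S_{t_\ell}S_{t_p}$ gives $(C_p)_\ell^{\,t_\ell^2-1}=1$, and $t_\ell^2-1$ is an $\ell$-adic unit. If $\ell=3$ and $p=2$, then $(C_2)_3$ is the value of a continuous homomorphism from a pro-2 group to $\mu_3$, so it is trivial. In the remaining cases we may assume that $p$ divides $|A|$. Then (\ref{ct}) gives $(C_p)_\ell=e(-(\alpha_\ell,\pi\beta_\ell-\beta_\ell))$, which is 1 by Lemma \ref{eps}. Thus $f$ is normalised.

If $f$ and $\xi f$ are both normalised, then $\xi$ is a root of unity in $K$, so $\xi^{24}=1$.
\end{proof}

If $f$ is a normalised GMF for $(g,h)$, then $f|\gamma$ is a normalised GMF for $(g^ah^c,g^bh^d)$ by (i) and (ii). So Proposition \ref{normal} proves the first assertion of Theorem \ref{main} and part (a).

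\subsection{The Genus Zero Property and the Coefficients of GMFs}

In this subsection $f$ is a nonconstant normalised GMF for $(g,h)$. The next proposition is the central step.

\begin{prop}\label{cusp}
For each $t\in\Zh$ there is a real $s$ such that $(f|d_t)(\tau)=f(\tau+s)$.
\end{prop}

\begin{proof}
Write $f=\zeta Z_{\alpha,\beta}$, so that $f|d_t=\zeta Z_{t\alpha,t^{-1}\beta}$. We first show that $f$ and $f|d_t$ take the same value at $\infty$. If $g$ is Fricke, so is $g^t$, and both functions have a pole.

Suppose that $g$ is non-Fricke, and put $m_\delta=\dim(W_\delta)_1$. The two values are
\[
\zeta\sum_{\delta\in\alpha+J}e((\delta,\beta))\,m_\delta
\qquad\text{and}\qquad
\zeta\sum_{\delta\in\alpha+J}e((\delta,\beta))\,m_{t\delta}.
\]
So it suffices to prove that $m_{t\delta}=m_\delta$ for $\delta$ over $g$. If $\Delta(\delta)\neq0$, both sides vanish. If $\Delta(\delta)=0$, then (M2) applies. The orbifold $V_\Lambda$ is a simple extension of $V^A$ in which each irreducible module occurs at most once. Hence it has a grading
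\[
V_\Lambda=\bigoplus_{\eta\in I}W_\eta
\]
by a subgroup $I\subset D$ containing $\delta$. The dual group of $I$ acts on $V_\Lambda$ by automorphisms. Every automorphism of $V_\Lambda$ acts on $(V_\Lambda)_1=\Lambda\otimes\C$ by an isometry of $\Lambda$ \cite{DN}, so this representation is rational. The Galois conjugate characters $\delta$ and $t\delta$ therefore occur in it with equal multiplicity, as required.

Let $\gamma\in SL(2,\Z)$ represent $d_t$. We have shown that $f$ takes the same value at the cusps $\infty$ and $\gamma\infty$. By (iii) these cusps are equivalent under $\Gamma_f$. Hence $f(\gamma\tau)=f(r\tau+s)$ for some real $r>0$ and $s$. But $f|d_t=\sigma_{t^2}^{-1}f$ has the same exponents as $f$, so $r=1$.
\end{proof}

Let $w$ be the width of the cusp $\infty$ for $\Gamma_f$. Then $f=\sum_na_nq^{n/w}$. By (iii), the first nonconstant term has $n=r$, where $r=-1$ if $g$ is Fricke and $r=1$ otherwise. In particular $w\in\Q$.

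\begin{lem}\label{lead}
We have $a_r=\xi\rho$, where $\xi\in\mu$ and $\rho^2\in\Q$.
\end{lem}

\begin{proof}
For $g$ Fricke this is (iii). Otherwise put $u=f-a_0$. By (iii), $u$ has no zeros in the upper half plane, so it is a modular unit for $\Gamma(L)$. Applying Proposition \ref{cusp} to $f|\gamma$ shows that
\begin{equation}\label{ord}
\mathrm{ord}_\infty(u|\gamma d_t)=\mathrm{ord}_\infty(u|\gamma)\qquad(\gamma\in SL(2,\Z),\ t\in\Zh).
\end{equation}

For nonzero $x=(x_1,x_2)\in(\frac1L\Z/\Z)^2$, let $G_x$ be the $12L$-th power of the Siegel function of index $x$. We use the following facts from \cite[Ch.~2]{KL}. We have $G_x|\gamma=G_{x\gamma}$, and the order of $G_x$ at $\infty$ depends only on $x_1$. The leading coefficient of $G_x$ lies in $\mu$ if $x_1\neq0$, and in $\mu\cdot(1-e(x_2))^{12L}$ if $x_1=0$. The divisors of the $G_x$ generate a subgroup of finite index in the group of cuspidal divisors of degree zero.

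So for some $m>0$, the function $u^m$ has the same divisor as a product $P=\prod_xG_x^{n_x}$. Put $P_t=\prod_xG_{tx}^{n_x}$. The vectors $tx\gamma$ and $x\gamma d_t$ have the same first coordinate, so $\mathrm{ord}_\infty(P_t|\gamma)=\mathrm{ord}_\infty(P|\gamma d_t)$. By (\ref{ord}), each $P_t$ has the same divisor as $u^m$. Hence
\[
u^{m\varphi(L)}=C\prod_x\Bigl(\prod_{t\in(\Z/L\Z)^\times}G_{tx}\Bigr)^{n_x}
\]
for a constant $C$. At every cusp, each inner product has leading coefficient in $\mu\cdot\Q^\times$, since $\prod_t(1-e(tx_2))$ is rational. The function $f$ has a pole at some cusp, and there the leading coefficient of $u$ lies in $\mu$. Therefore $C\in\mu\cdot\Q^\times$, and some power of $a_1$ is rational.

Since $a_1$ is cyclotomic, all conjugates of $|a_1|^2$ are positive real numbers. Some power of $|a_1|^2$ is rational, so $|a_1|^2\in\Q$. Take $\rho=|a_1|$. Then $\xi=a_1/\rho$ is a root of unity.
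\end{proof}

\begin{prop}\label{K}
Choose $\kappa\in\Q$ with $e(r\kappa/w)=\xi^{-1}$. Then the coefficients $a_n\xi^{-rn}$ of $f(\tau+\kappa)$ lie in $K$. Moreover, for any $\kappa\in\Q$ such that $f(\tau+\kappa)$ has coefficients in $K$, the conclusion of Theorem \ref{main}(c) holds.
\end{prop}

\begin{proof}
Since $f$ is normalised, $\sigma_{t^2}f=f|d_{1/t}$. By Proposition \ref{cusp} there is therefore a constant $\eta$ with $\sigma_{t^2}a_n=\eta^na_n$ for all $n$. Taking $n=r$ and using $\rho\in K$ gives $\eta=\sigma_{t^2}(\xi^r)/\xi^r$. So $\sigma_{t^2}$ fixes $a_n\xi^{-rn}$ for every $t$.

Now let $F(\tau)=f(w\tau+\kappa)$ have coefficients in $K$. By (ii), $S_tF=F$, and hence $F|d_t=F$ for all $t$. The translations fixing $F$ are the integer ones, by the definition of $w$. Also $F$ is fixed by some $\Gamma(N)$. The group $\Gamma_0(N)/\Gamma(N)$ is generated by the $d_t$ and $\tau\mapsto\tau+1$, so $F$ is fixed by $\Gamma_0(N)$.
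\end{proof}

A constant normalised GMF lies in $K$, since $S_t$ acts on it as $\sigma_{t^2}$. This completes the proof of Norton's refined conjecture. It remains to replace $K$ by $K_0$.

\subsection{GMFs for $\langle g,h\rangle\simeq\Z_p\times\Z_p$}

Let $A\simeq\Z_p\times\Z_p$ with $p\geq5$, so that $p\in\{5,7,11,13\}$. Take $\pi$ as in Lemma \ref{galois}, with $t$ a primitive root modulo $p$. It acts as $t^{-1}$ on $J$ and as $t$ on $D/J$, and $t^2\not\equiv1$ modulo $p$. So $D=J\oplus A'$, where $A'=\ker(\pi-t)$. On $A'$ we have $\Delta=t^2\Delta$, so $\Delta=0$ there.

Choose $\alpha,\beta\in A'$ and put $f=Z_{\alpha,\beta}$. By (\ref{ct}), $f$ is normalised. It is fixed by $\Gamma(p)$, and it is the trace of a lift of order dividing $p$. No constants appear in (\ref{SL}).

\begin{prop}\label{prime}
If $f$ is nonconstant, then $\Gamma_f$ is the preimage in $PSL(2,\Z)$ of one of the following subgroups $H$ of $L_2(p)$, where $B$ denotes a Borel subgroup.
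\begin{center}
\begin{tabular}{|l|l|}
\hline
$p$ & $H$\\ \hline
$5$ & $B$, $2^2$, $S_3$, $A_4$\\ \hline
$7$ & $B$, $A_4$, $S_4$\\ \hline
$11$ & $A_5$\\ \hline
$13$ & $B$\\ \hline
\end{tabular}
\end{center}
For $p=13$, either $f=2$ or $f$ is an $SL(2,\Z)$-transform of $T_{13B}(\tau/13)$. In both cases an integer translate of $f$ has rational coefficients.
\end{prop}

\begin{proof}
Let $f$ be nonconstant. After a modular transformation we may assume that $g$ is Fricke. If $\gamma'\in SL(2,\Z)$ and $\gamma'\infty$ is a pole of $f$, then by (M1)
\[
f|\gamma'=\omega q^{-1/p}+0+\cdots,\qquad\omega^p=1.
\]
Any $\gamma\in\Gamma_f$ sends $\infty$ to such a pole, so $\gamma\tau=\gamma'(a\tau+s)$ with $a>0$ and $s$ real. Comparing the leading terms of $f$ and $f|\gamma'$ gives $a=1$ and $s\in\Z$. Thus $\Gamma_f$ is the preimage of a subgroup $H\subset L_2(p)$, and $H$ does not contain $\tau\mapsto\tau+1$.

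Apply Proposition \ref{cusp} to each $f|\gamma$. The number $s$ there must now be an integer. It follows that the stabiliser in $H$ of every point of the projective line over $\mathbf F_p$ contains a cyclic group of order $(p-1)/2$.

We now use Dickson's list of subgroups of $L_2(p)$. If $p$ divides $|H|$, then $H$ is a Borel subgroup, since $H\neq L_2(p)$. This is impossible for $p=11$, because $\Gamma_0(11)$ has genus one. If $p$ does not divide $|H|$, each point stabiliser is cyclic of order $(p-1)/2$ and fixes exactly two points. So $H$ has exactly $(p+1)/2$ cyclic subgroups of order $(p-1)/2$. Among the cyclic and dihedral subgroups and the groups $A_4,S_4,A_5$, this leaves those in the table. None remains for $p=13$.

For $p=13$, an integer translation of $\tau$ makes $H$ lower triangular. Then $f=\omega T_{13B}(\tau/13)$. This function is fixed by all $d_t$ and $S_t$, so $\omega\in K$ and $\omega=1$. Its transforms are the $T_{13B}((\tau+j)/13)$ and $2+13\,\eta(13\tau)^2/\eta(\tau)^2$.

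Finally, let $p=13$ and let $f$ be constant. Then $g\in13B$ and $\dim V(g)_1=2$. So $f$ is a sum of two 13th roots of unity that is fixed by a Galois group of order 6. Hence $f=2$.
\end{proof}

The groups $S_3$ for $p=5$, $A_4$ and $S_4$ for $p=7$, and $A_5$ for $p=11$ are those of \cite[Propositions 1--3]{IT2}. Proposition 4 of \cite{IT2} proposes $H=A_4$ for $p=13$, starting from an assumed class structure. The preimage of this $A_4$ has index 91, seven cusps, three elliptic points of order 2 and four of order 3, so its genus is
\[
1+\tfrac{91}{12}-\tfrac34-\tfrac43-\tfrac72=3.
\]
The assumed class structure does not occur. By Proposition \ref{prime}, if one of the fourteen subgroups of order 13 in $A$ is Fricke, then exactly thirteen are.

\subsection{The Field of Coefficients}

\begin{proof}[End of the proof of Theorem \ref{main}]
The field $K_0$ is the subfield of $K$ fixed by the groups $\Z_p^\times$ with $p\geq13$. Let $f\neq0$ be a normalised GMF. If $A\simeq\Z_{13}\times\Z_{13}$, then (b) follows from Propositions \ref{normal} and \ref{prime}, since $K_0$ contains the 24th roots of unity.

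Otherwise (M4) gives $|A_p|\leq p$ for every $p\geq13$. An integer translation of $\tau$ replaces $h$ by $g^jh$. So we may assume that for each such $p$ either $g_p=1$ or $h_p=1$. Write $f=\zeta Z_{\alpha,\beta}$, with $\alpha_p=0$ or $\beta_p=0$ accordingly.

Let $p\geq13$ and $t\in\Z_p^\times$. By (\ref{ct}), $c_t$ has order prime to $p$. The equation $S_tf=f$ reads $\zeta_p^{t^2-1}c_t=1$. Hence $c_t=1$ for all such $t$, and $\zeta_p=1$. By (\ref{three}), $\sigma_tZ_{\alpha,\beta}$ equals $Z_{\alpha,\beta}$ if $\beta_p=0$, and equals $S_tZ_{\alpha,\beta}=Z_{\alpha,\beta}$ if $\alpha_p=0$. So $\sigma_tf=f$. This proves (b) when $f$ is constant.

If $f$ is nonconstant, then $\Z_p^\times$ fixes $a_r^2=\xi^2\rho^2$, so $\xi_p=1$. It therefore fixes all the coefficients $a_n\xi^{-rn}$ of Proposition \ref{K}, and these lie in $K_0$. This proves (b). Part (c) follows from Proposition \ref{K}.
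\end{proof}

\section{Conclusions}

The quadratic irrationalities and the $\Gamma_0(p^2)$ invariance found in \cite{IT2} for $p=5,7,11$ are instances of a property of all GMFs. The rational form of the Moonshine Module gives the normalisation. The rationality of the Leech lattice controls the non-Fricke cusps, and the hauptmodul property turns this into a symmetry of the whole function. The uniqueness of the Moonshine Module is not needed.

The expansions in \cite{IT2} display $\sqrt5$, $\sqrt{-7}$ and $\sqrt{-11}$, but we have not shown that $K_0$ is the smallest possible field. Nor have we identified the constants in Theorem \ref{main}(a) with those of a 3-cocycle of $\M$, as proposed in \cite{GPV}. By Theorem \ref{main}(c), a complete table of nonconstant GMFs can now be sought, up to affine changes of $\tau$ and of the function, among hauptmoduls for genus zero groups containing some $\Gamma_0(N)$.

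\end{document}
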